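\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\J}{\mathcal J}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathbb E}
\newcommand{\Op}{\operatorname{Op}_h}

\begin{document}
\title[Nodal domains beyond the square root]{Number of nodal domains of eigenfunctions on Sinai billiards: beyond the square root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jung and Zelditch showed that on a non-positively curved surface with concave boundary the number $N(\phi_j)$ of nodal domains tends to infinity along a density one subsequence of any Dirichlet or Neumann eigenbasis. Their argument gives no rate. We prove that $N(\phi_j)\ge\lambda_j^{1/2+\delta}$ along a density one subsequence, where $\lambda_j^2$ is the eigenvalue and $\delta>0$ depends only on the surface. Corners and flat walls are allowed if the billiard is ergodic. The dispersive estimate for the Cauchy data stops at the exponent $1/2$. We pass it by combining the hyperbolicity of the billiard with Bourgain's sum-product theorem.
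\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a compact surface with $\partial M\neq\emptyset$, and let $\{\phi_j\}$ be a real orthonormal basis of $L^2(M)$ with
\[
-\Delta\phi_j=\lambda_j^2\phi_j,\qquad \phi_j|_{\partial M}=0\quad(\text{resp. }\partial_\nu\phi_j|_{\partial M}=0),
\]
ordered by the eigenvalues. We write $N(\phi_j)$ for the number of components of $M\setminus(\partial M\cup\{\phi_j=0\})$, and $K$ for the Gauss curvature. Jung and Zelditch \cite[Theorem 1.1]{JZ} proved that $N(\phi_j)\to\infty$ for almost all $j$ when $M$ is a Sinai--Lorentz billiard. We begin with our result for these surfaces.

\begin{theorem}\label{main}
Let $M$ be obtained from a closed surface with $K\le0$ by removing finitely many smooth, strictly convex discs with disjoint closures. There is $\delta=\delta(M)>0$ such that, for every Dirichlet or Neumann eigenbasis, there is a set $A\subset\mathbb N$ of density one with
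\[
N(\phi_j)\ge\lambda_j^{\frac12+\delta}\qquad(j\in A).
\]
\end{theorem}

The proof applies to a larger class of tables.

\begin{definition}
Let $X$ be a closed connected surface with $K\le0$. Let $M\subset X$ be a compact connected domain bounded by finitely many disjoint, piecewise smooth, simple closed curves, whose corners have interior angles in $(0,\pi)$. Let $k_g$ be the geodesic curvature of $\partial M$, counted as positive on a convex obstacle. We call $M$ \emph{semi-dispersing} if $k_g\ge0$ and $k_g\not\equiv0$.

The \emph{Cauchy data} of $\phi_j$ are $u_j=\lambda_j^{-1}\partial_\nu\phi_j|_{\partial M}$ in the Dirichlet case and $u_j=\phi_j|_{\partial M}$ in the Neumann case. We let $n(u_j)$ be the number of sign changes of $u_j$ on $\partial M$.
\end{definition}

\begin{theorem}\label{general}
Let $M$ be semi-dispersing, with ergodic billiard flow. There is $\delta=\delta(M)>0$ such that, for every Dirichlet or Neumann eigenbasis, there is a set $A\subset\mathbb N$ of density one with
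\[
n(u_j)\ge\lambda_j^{\frac12+\delta}\quad\text{and}\quad N(\phi_j)\ge\lambda_j^{\frac12+\delta}\qquad(j\in A).
\]
\end{theorem}

Theorem \ref{main} is a special case. The ergodicity of its billiards is quoted from \cite[Proposition 2.1]{JZ}, where it is deduced from \cite{KSS}. Since plane domains embed in flat tori, Theorem \ref{general} also covers Sinai's square with a disc removed \cite{Si}, and ergodic plane tables with concave walls and corners. No assumption is made on the horizon.

\subsection{Outline of the proof of Theorem \ref{general}}

As in \cite{GRS,JZ}, an Euler characteristic count reduces the problem to bounding $n(u_j)$ from below. This is done by comparing two estimates for $\|u_j\|_1=\int_{\partial M}|u_j|\,ds$. The upper bound comes from a Kuznecov type inequality, applied on all scales at once.

\begin{proposition}\label{kuz}
For a set of $j$ of density one,
\[
\|u_j\|_1^2\le (n(u_j)+1)\,\lambda_j^{-1}(\log\lambda_j)^3.
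\]
\end{proposition}

The lower bound is the main analytic result.

\begin{theorem}\label{L1}
Under the hypotheses of Theorem \ref{general} there is $\delta=\delta(M)>0$ such that $\|u_j\|_1>\lambda_j^{-\frac14+\delta}$ for a set of $j$ of density one.
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{L1}}

Put $h=\lambda_j^{-1}$ and $u=u_j$. Let $d(x,y)$ be the length of a chord joining two boundary points. Quantum ergodicity and Green's formula give
\begin{equation}\label{idea}
h^{-1/2}\Big|\iint e^{id(x,y)/h}\,b(x,y)\,u(x)u(y)\,dx\,dy\Big|\ge c>0
\end{equation}
for suitable smooth $b$. Taking absolute values yields $\|u\|_1\gtrsim h^{1/4}$, which corresponds to the exponent $1/2$ in Theorem \ref{general}. To do better we must find cancellation in \eqref{idea}. For the model phase $xy$ there are two kinds of functions for which there is none: wave packets of width $h^{1/2}$, and Dirac combs of spacing comparable to $h^{1/2}$ (compare \cite{DS}).

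Wave packets are excluded by hyperbolicity. Write
\[
\mathcal E_\delta=\{j:\ \|u_j\|_1\le\lambda_j^{-1/4+\delta}\}.
\]

\begin{proposition}\label{cluster}
Under the hypotheses of Theorem \ref{general} there is $\kappa=\kappa(M)\in(0,1)$ with the following property. For each $\epsilon\in(0,\frac1{20}]$ there is a set $A_\epsilon$ of density one such that, if $0<\delta<\kappa\epsilon/2$, then
\[
\sup_H\int_Hu_j^2\,ds\to0\qquad(j\to\infty,\ j\in A_\epsilon\cap\mathcal E_\delta).
\]
Here $H$ runs over all unions of at most $h^{-\kappa\epsilon}$ arcs of length at most $h^\epsilon$.
\end{proposition}

Combs are excluded by the nonlinearity of $d$.

\begin{proposition}\label{bilinear}
Let $I,I'$ be compact intervals. Let $d$ be real and smooth near $I'\times I$, with
\begin{equation}\label{curved}
d_{xy}\ne0,\qquad \partial_x\partial_y\log|d_{xy}|\ne0 .
\end{equation}
For each $\kappa\in(0,1)$ there is $\sigma=\sigma(\kappa)>0$ such that the following holds for small $h$. Let $\mu,\nu$ be measures of mass at most $1$ on $I,I'$. Suppose that each of them gives to every interval of length $r$ a mass
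\begin{equation}\label{frost}
\le r^\kappa\quad\text{if }h\le r\le h^\sigma,\qquad\text{and}\qquad \le h^{\frac12-\sigma}\quad\text{if }r=h.
\end{equation}
Then for all measurable $f,g$ with $|f|,|g|\le1$,
\[
\Big|\iint e^{id(x,y)/h}f(y)g(x)\,d\mu(y)\,d\nu(x)\Big|\le h^\sigma.
\]
\end{proposition}

We show in \S\ref{scurved} that \eqref{curved} holds for certain chords that nearly graze a concave wall. If $j\in\mathcal E_\delta$, Proposition \ref{cluster} lets us apply Proposition \ref{bilinear} to the measure $|u|\,ds$, suitably trimmed and normalized. This contradicts \eqref{idea}.

\subsection{Related and future work}

Hezari \cite{He} extended the theorem of \cite{JZ} to all piecewise smooth ergodic billiards, again without a rate. Zelditch \cite{Ze} obtained the lower bound $(\log\lambda_j)^a$, $a<\frac16$, for almost all even or odd eigenfunctions on closed negatively curved surfaces with a reflection. He conjectured there that a logarithmic bound holds in the setting of \cite{JZ}. Theorem \ref{main} implies this. For individual eigenfunctions, mainly on arithmetic surfaces, see \cite{GRS,JJ,Zn}.

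Several of our tools have known sources. The comparison of $\int|u|$ with $|\int u|$ is taken from \cite{GRS,JZ}, and the dyadic decomposition in Proposition \ref{kuz} is that of Rademacher and Menshov. Lower bounds for $L^1$ norms via $L^1\to L^\infty$ estimates appear in \cite{SZ}. Dispersion over logarithmic times is the mechanism of Anantharaman \cite{An}. Sum-product estimates were brought to spectral problems for hyperbolic flows by Bourgain and Dyatlov \cite{BD}. The second condition in \eqref{curved} is akin to the Blaschke curvature condition of Raz and Zahl \cite{RZ}.

Our $\delta$ is small and we do not compute it. We also fall short of the expected orders, which are $\lambda_j$ for $n(u_j)$ \cite{BGS} and $\lambda_j^2$ for $N(\phi_j)$ \cite{BS}. The first of these is an upper bound for analytic plane domains \cite{TZ}. The bound $n(u_j)\ge\lambda_j^{1-\epsilon}$ would follow from $\|u_j\|_1\ge\lambda_j^{-\epsilon/3}$. Our method does not give this, since \S\ref{sbilinear} relies on near equality in the uncertainty principle.

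\section{Billiards on non-positively curved surfaces with concave walls}

From now on $M$ satisfies the hypotheses of Theorem \ref{general}.

\subsection{Billiard map and chords}

An inward unit vector on $\partial M$ is written $\rho=(s,\theta)$, where $s$ is arclength and $\theta\in(0,\pi)$ is the angle with the tangent. We put $\eta=\cos\theta$. The billiard map $\beta$ preserves $ds\,d\eta$ and is ergodic. The free path $\tau(\rho)$ is integrable by Santal\'o's formula.

A \emph{chord} is a geodesic segment in $M$ which meets $\partial M$ exactly at its ends. It is \emph{transversal} if neither end is a corner or a tangency. The vectors starting a transversal chord form an open set of full measure.

There are no conjugate points, since $K\le0$. So the ends of a transversal chord lie in small closed arcs $I,I'$ such that any $y\in I$ and $x\in I'$ are joined by a nearby transversal chord, whose length $d(x,y)$ is smooth. We call $I'\times I$ a \emph{patch}. If $\theta(x,y)$ is the angle of the chord at $y$, then
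\begin{equation}\label{dder}
d_y=-\cos\theta,\qquad d_{xy}=\theta_x\sin\theta\ne0,\qquad d_{yy}=k_\circ\sin^2\theta+k_g\sin\theta>0 .
\end{equation}
Here $k_\circ>0$ is the curvature at $y$ of the geodesic circle about $x$.

Let $\J$ be the length of a normal Jacobi field along a billiard trajectory. It satisfies $\J''=-K\J$ between impacts. At an impact $\J$ is continuous and $\J'$ increases by $2k_g\J/\sin\theta$. Hence, if $\J>0$ and $\J'\ge0$ initially, then $\J$ is nondecreasing, and its values at successive impacts satisfy
\begin{equation}\label{expand}
\J_{i+1}\ge(1+2k_{g,i}\tau_i)\,\J_i .
\end{equation}

\subsection{Typical trajectories}

The next lemma is of a kind familiar from Pesin theory for billiards \cite{KS}.

\begin{lemma}\label{typical}
There are constants $c_0,C_1>0$ and sets $G_k$ of vectors $\rho$, whose complements have measure $o(1)$ as $k\to\infty$, such that the following holds on the ball of radius $e^{-C_1k}$ about any point of $G_k$.
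\begin{enumerate}
\item The first $k$ chords are transversal, with $\sin\theta\ge e^{-C_1k}$ at their ends, and their total length is at most $C_1k$. The chords and their end points, angles and lengths have derivatives of order at most $4$ bounded by $e^{C_1k}$.
\item $\prod_{i<k}(1+2k_{g,i}\tau_i)\ge e^{c_0k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal S\subset SX$ consist of the unit vectors based at a corner or tangent to a side of $M$. It is a finite union of compact curves. Let $e(\rho)\le1$ be the distance from $\mathcal S$ to the velocity curve of the chord of $\rho$, truncated at $1$. Put $c(\rho)=1+\tau(\rho)+\log(1/e(\rho))$.

We claim that $\{e<\epsilon\}$ has measure $O(\epsilon)$. A chord of length at least $\epsilon$ with $e<\epsilon$ spends time $\epsilon$ in the $C\epsilon$-neighbourhood of $\mathcal S$. This neighbourhood has volume $O(\epsilon^2)$, so Santal\'o's formula gives the claim for these chords. A shorter chord with $e<\epsilon$ starts within $C\epsilon$ of a corner or at an angle $O(\epsilon)$ with $\partial M$. This proves the claim, and so $c$ is integrable.

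Wherever the chord comes within $e(\rho)^2/C$ of $\partial M$, it is at distance $\gtrsim e(\rho)$ from the corners and makes an angle $\gtrsim e(\rho)$ with the nearby side. It therefore crosses that side nearby, so this happens only near its ends. The geodesic flow at time $t$ has $C^4$ norm at most $e^{C(1+t)}$. By the implicit function theorem, $\beta$ and $\tau$ are smooth on the ball of radius $e^{-Cc(\rho)}$ about $\rho$, with $C^4$ norms at most $e^{Cc(\rho)}$.

Let $G_k$ be the set where
\[
\sum_{i\le k}c(\beta^i\rho)\le C_0k,\qquad \sum_{i<k}\log(1+2k_g\tau)(\beta^i\rho)\ge2c_0k .
\]
The function $\log(1+2k_g\tau)$ has positive integral, because $k_g\not\equiv0$. By the ergodic theorem the complement of $G_k$ has measure $o(1)$ if $C_0$ is large and $c_0$ is small. The chain rule gives (1). After enlarging $C_1$, the second sum varies by $O(1)$ over the ball, which gives (2) for large $k$.
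\end{proof}

\subsection{Nonlinearity of the length of nearly grazing chords}\label{scurved}

\begin{lemma}\label{patch}
There is a patch on which \eqref{curved} holds.
\end{lemma}

\begin{proof}
Take an arc of $\partial M$ on which $k_g\ge c>0$. Let $\Gamma(t,s)$, $t>0$, be the geodesic of $X$ tangent to the arc at $s$. The metric pulled back by $\Gamma$ is $d(t+s)^2+\J^2ds^2$, where $\J(0)=0$ and $\J'(0)=k_g$, so that $\J\ge ct$. Thus $\Gamma$ is a local isometry from a surface containing compact geodesic balls of arbitrarily large radius. It is therefore onto $X$.

Hence for $s$ in some open interval the geodesic leaves $M$. By Sard's theorem, for almost every $s$ it misses the corners and is not tangent to $\partial M$ at any $t>0$. For small $t>0$ it lies in the interior of $M$. We obtain a chord which is tangent to $\partial M$ at a point $y_0$ with $k_g(y_0)>0$, and transversal at its other end $x_0$.

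The length $d(x,y)$ of the nearby geodesics of $X$, and their signed angle $\theta(x,y)$ at $y$, are smooth near $(x_0,y_0)$. At that point $\theta=0$, $\theta_x\ne0$ and $|\theta_y|=k_g(y_0)\neq0$. Since $d_{xy}=\theta_x\sin\theta$, the function $\log|d_{xy}|-\log|\theta|$ is smooth, and
\[
\partial_x\partial_y\log|d_{xy}|=-\theta_x\theta_y\,\theta^{-2}+O(|\theta|^{-1}).
\]
Nearby pairs with $\theta>0$ small are joined by transversal chords, and \eqref{curved} holds there.
\end{proof}

\section{Boundary quantum ergodicity}

Let $a(y,\eta)$ be smooth and compactly supported in $\{|\eta|<1\}$, over a short arc free of corners. With a cutoff $\chi$ equal to $1$ near that arc, put
\[
\Op(a)u(y)=\frac1{2\pi h}\iint a(y,\eta)e^{i(s-y)\eta/h}\chi(s)u(s)\,ds\,d\eta .
\]
We extend this to finite sums of such symbols. Let $\omega$ be the measure $c_M(1-\eta^2)^{\pm1/2}ds\,d\eta$ on $\{|\eta|<1\}$, where $c_M>0$ is a normalizing constant. The upper sign is for the Dirichlet case and the lower sign for the Neumann case.

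\begin{theorem}[{\cite[Theorem 1]{Bu}}, see also \cite{HZ}]\label{QE}
If the billiard flow is ergodic, there is a set of $j$ of density one along which $\|u_j\|_2^2\to\omega(1)$ and $\langle\Op(a)u_j,u_j\rangle\to\omega(a)$ for all $a$, where $h=\lambda_j^{-1}$.
\end{theorem}

By the symbol calculus, along the same set,
\begin{equation}\label{QE2}
\|u_j-\Op(a)u_j\|_2^2\to\omega(|1-a|^2).
\end{equation}

\section{Transport of the Cauchy data along billiard trajectories}

In this section $\phi=\phi_j$, $u=u_j$ and $h=\lambda_j^{-1}$. We consider only those $j$ for which $\|u\|_1\le1$. Implied constants may depend on the patch, but exponents do not.

\subsection{Green's formula in a beam}

A \emph{beam} is a smooth family $\Gamma(t,y)$, $t_-(y)\le t\le t_+(y)$, of unit speed transversal chords, for which the pulled back metric is $dt^2+\J^2dy^2$ with $\J>0$. Let $\varpi=1$ in the Dirichlet case and $\varpi=\sin\theta$ in the Neumann case, where $\theta$ is the angle at an end of the chord. For compactly supported $\psi(y)$ put
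\[
\alpha=\psi\J^{-1/2},\qquad Q_\pm=\int_{t=t_\pm}u\,\alpha\,\varpi\,e^{it/h}\,ds .
\]
All integrals are taken over the parameter domain, so the beam may overlap itself in $M$.

\begin{lemma}\label{green}
With a sign depending only on the boundary condition,
\[
|Q_+\pm Q_-|\le h\int|\phi|\,|\Delta\alpha|\,dA+h\int_{t=t_\pm}|u|\,|\nabla\alpha|\,ds .
\]
\end{lemma}

\begin{proof}
Let $w=\alpha e^{it/h}$. Since $2\alpha_t+\alpha\J_t/\J=0$, we have $(h^2\Delta+1)w=h^2e^{it/h}\Delta\alpha$. Green's formula gives
\[
h\int\phi\,e^{it/h}\Delta\alpha\,dA=\int_{t=t_\pm}(\phi\,h\partial_\nu w-w\,h\partial_\nu\phi)\,ds .
\]
In the Dirichlet case the right side is $-Q_+-Q_-$. In the Neumann case we use $h\partial_\nu w=(\pm i\alpha\sin\theta+h\partial_\nu\alpha)e^{it/h}$ on $t=t_\pm$.
\end{proof}

Reflection preserves $t$, $\J$ and $\sin\theta$. So the quantity $Q_+$ of a beam equals the quantity $Q_-$ of the reflected beam.

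\subsection{One chord}

\begin{lemma}\label{transfer}
Let $a$ be supported in a small enough neighbourhood of the initial point $(y_0,\eta_0)$ of a transversal chord, and let $I'\times I$ be a patch about that chord. There is $b\in C_0^\infty(I'\times I)$ such that, for bounded $f$,
\[
\int f\,\Op(a)u\,dy=\B(f,u)+O(\|f\|_1),
\]
where
\[
\B(f,g)=h^{-1/2}\iint e^{id(x,y)/h}b(x,y)f(y)g(x)\,dx\,dy .
\]
\end{lemma}

\begin{proof}
Fix $\eta$ near $\eta_0$. Consider the chords leaving the points $s\in\operatorname{supp}\chi$ with $\cos\theta=\eta$, parametrized so that $t_-(s)=\eta s$. At $t_-$ we have $\J=\sin\theta$ and $\J'=k_g\ge0$, so these chords form a beam. Its overlap is bounded. By Lemma \ref{green}, uniformly in $\eta$,
\[
\int\chi(s)u(s)e^{i\eta s/h}ds=\int u(x)\,\alpha_1(x,\eta)\,e^{i(\eta s+d(x,s))/h}dx+O(h).
\]
On the right, $\alpha_1$ is smooth and $s=s(x,\eta)$ solves $d_y(x,s)=-\eta$.

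Insert this into the definition of $\Op(a)u(y)$. The error becomes $O(1)$. The phase $\Psi=\eta(s-y)+d(x,s)$ has $\Psi_\eta=s-y$ and $\Psi_{\eta\eta}=-1/d_{yy}\ne0$, by \eqref{dder}. Its critical value is $d(x,y)$. Stationary phase in $\eta$ gives the kernel $h^{-1/2}e^{id/h}b+O(h^{1/2})$.
\end{proof}

Since $d_{xy}\ne0$, H\"ormander's $L^2$ bound for oscillatory integrals \cite{Ho} applies. Together with the trivial bound it gives
\begin{equation}\label{Bbounds}
|\B(f,g)|\lesssim\|f\|_2\|g\|_2,\qquad |\B(f,g)|\lesssim h^{-1/2}\|f\|_1\|g\|_1 .
\end{equation}

\subsection{Many chords}

Fix a patch. An \emph{$r$-bump at $y_0$} is a function $\psi$ on $I$, supported within $O(r)$ of $y_0$, with $|\psi^{(n)}|\lesssim r^{-n}$ for $n\le2$.

\begin{lemma}\label{many}
There is $\kappa=\kappa(M)\in(0,1)$ with the following property. There are sets $G(r)\subset I'\times I$, whose complements have area $o(1)$ as $r\to0$, such that
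\[
\Big|\int u\,\psi\,e^{id(x,y)/h}dy\Big|\lesssim r^{2\kappa}\|u\|_1+hr^{-3}
\]
whenever $(x,y_0)$ is within $O(r)$ of $G(r)$ and $\psi$ is an $r$-bump at $y_0$.
\end{lemma}

\begin{proof}
Let $k=\lfloor c_1\log(1/r)\rfloor$, where $c_1=c_1(M)>0$ is small. Let $\rho(x,y)$ be the reflected direction at $y$ of the chord coming from $x$. By \eqref{dder}, $\rho$ is a diffeomorphism onto its image. Put $G(r)=\rho^{-1}(G_k)$. If $c_1$ is small, Lemma \ref{typical} applies to $\rho(x,y)$ for all $y\in\operatorname{supp}\psi$.

Follow the rays from $x$ through these points $y$, with $t=d(x,y)$ at $y$, along $k$ further chords. At the first impact $\J=\sin\theta\asymp1$ and $\J'\ge0$. So we obtain $k$ successive beams, with $\J\gtrsim1$ throughout. By \eqref{expand}, $\J\gtrsim e^{c_0k}$ at the last impact. After multiplying $\psi$ by a smooth bounded factor, the integral to be estimated is the quantity $Q_-$ of the first beam.

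By Lemma \ref{typical}, $|\nabla\alpha|+|\Delta\alpha|\lesssim r^{-2}e^{Ck}$. Each parametrization $\Gamma$ has Jacobian $\gtrsim1$ and $C^2$ norm at most $e^{Ck}$, so it is injective on squares of side $e^{-C'k}$. Hence the beams cover each point of $M$ at most $e^{C''k}$ times. At each impact, $y$ is mapped monotonically onto a short arc. The errors in the $k$ applications of Lemma \ref{green} therefore add up to $O(hr^{-2}e^{C'''k})$, which is $O(hr^{-3})$ if $c_1$ is small.

At the last impact $|Q_+|\le\sup|\alpha|\,\|u\|_1\lesssim e^{-c_0k/2}\|u\|_1$. We take $\kappa=c_0c_1/4$.
\end{proof}

The pairs outside $G(r)$ will be handled by averaging over $j$.

\begin{lemma}\label{bessel}
Let $r=\lambda^{-\epsilon}$ with $0<\epsilon\le\frac1{20}$. For $x\in I'$ and an $r$-bump $\psi$,
\[
\sum_{\lambda\le\lambda_j<2\lambda,\ \|u_j\|_1\le1}\Big|\int u_j\,\psi\,e^{i\lambda_jd(x,y)}dy\Big|^2\lesssim\lambda r .
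\]
\end{lemma}

\begin{proof}
Use the chords from $x$ to $\operatorname{supp}\psi$, with $t$ the distance from $x$. Choose $\alpha$ so that the integral is $Q_+$. Let $\zeta(t)$ be a fixed smooth function which vanishes for small $t$ and equals $1$ near $t_+$. The proof of Lemma \ref{green}, applied to $\zeta\alpha e^{it/h}$, gives
\[
|Q_+|\le2|\langle\phi_j,W_{\lambda_j}\rangle|+O(hr^{-2}),
\]
where $W_\xi$ is the push-forward to $M$ of $\zeta'\alpha e^{i\xi t}$. We have $\|W_\xi\|_2^2+\|\partial_\xi W_\xi\|_2^2\lesssim r$. For a unit interval $\Lambda$, Sobolev's inequality in $\xi$ and Bessel's inequality give
\[
\sum_{\lambda_j\in\Lambda}|\langle\phi_j,W_{\lambda_j}\rangle|^2\lesssim\int_\Lambda\sum_j\big(|\langle\phi_j,W_\xi\rangle|^2+|\langle\phi_j,\partial_\xi W_\xi\rangle|^2\big)d\xi\lesssim r .
\]
There are $O(\lambda)$ such intervals. By Weyl's law the errors contribute $O(r^{-4})$, and $r^{-4}\le\lambda r$.
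\end{proof}

\subsection{Proof of Proposition \ref{cluster}}

Let $\lambda$ be the power of $2$ with $\lambda\le\lambda_j<2\lambda$, and let $r=\lambda^{-\epsilon}\asymp h^\epsilon$. Take a smooth nonnegative partition of unity $\{\chi_i\}$ on $\partial M$ at scale $r$. Given $H$, let $\chi_H$ be the sum of those $\chi_i$ whose supports meet $H$. There are $O(r^{-\kappa})$ of them, and $1_H\le\chi_H\le1$.

Fix $a$ and $\B$ as in Lemma \ref{transfer}. We first show that
\begin{equation}\label{onepatch}
\sup_H|\B(\chi_Hu,u)|\to0
\end{equation}
as $j\to\infty$ in $\mathcal E_\delta$, outside a set of density zero which does not depend on $\delta$. Put
\[
T_{il}(x)=h^{-1/2}\chi_l(x)\int e^{id(x,y)/h}b(x,y)\chi_i(y)u(y)\,dy .
\]
Among the pairs $(i,l)$ for which $\operatorname{supp}\chi_l\times\operatorname{supp}\chi_i$ meets $\operatorname{supp}b$, call a pair \emph{good} if this product meets $G(r)$, and \emph{bad} otherwise. There are $o(r^{-2})$ bad pairs.

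Let $Y_j=\sum_{\rm bad}\|T_{il}\|_2^2$ if $\|u_j\|_1\le1$, and $Y_j=0$ otherwise. By Lemma \ref{bessel}, each bad pair contributes $O(\lambda^2r^2)$ to $\sum_{\lambda\le\lambda_j<2\lambda}Y_j$. So this sum is $o(\lambda^2)$. By Lemma \ref{density}, $Y_j\to0$ along a set of density one. We may also assume that Theorem \ref{QE} holds along this set.

We have $\B(\chi_Hu,u)=\int u\sum T_{il}\,dx$, where $i$ runs over the indices occurring in $\chi_H$. By Lemma \ref{many} the good pairs contribute
\[
\lesssim h^{-1/2}r^{-\kappa}\big(r^{2\kappa}\|u\|_1+hr^{-3}\big)\|u\|_1\lesssim h^{\kappa\epsilon-2\delta}+h^{1/2}r^{-4}=o(1).
\]

For the bad pairs, note that $\langle T_{il},T_{i'l'}\rangle=O(h^\infty)$ unless the supports of $\chi_i,\chi_{i'}$ are within $r$ of each other and those of $\chi_l,\chi_{l'}$ meet. Indeed, if $|y-y'|\ge r$, each integration by parts in $x$ gains a factor $h/r^2$, because $|d_x(x,y)-d_x(x,y')|\gtrsim|y-y'|$. So any sum of bad terms $T_{il}$ has squared $L^2$ norm $O(Y_j)+O(h^\infty)$. Since $\|u\|_2\lesssim1$, this proves \eqref{onepatch}.

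Now let $a$ be a finite sum of symbols as in Lemma \ref{transfer}. By that lemma, \eqref{onepatch} and \eqref{QE2},
\[
\int_Hu^2\le\int\chi_Hu\,(u-\Op(a)u)+\int\chi_Hu\,\Op(a)u\le C\,\omega(|1-a|^2)^{1/2}+o(1),
\]
with $C$ independent of $a$. The initial points of transversal chords form an open set of full $\omega$-measure. So partitions of unity provide a sequence of such symbols with $\omega(|1-a|^2)\to0$. Lemma \ref{density} gives one set $A_\epsilon$ of density one which serves for all of them. \qed

\section{A bilinear exponential sum: Proof of Proposition \ref{bilinear}}\label{sbilinear}

We use the following theorem of Bourgain \cite{Bo}, in the form given in \cite[Proposition 3.2]{BD}.

\begin{theorem}\label{bourgain}
For each $\kappa'>0$ there are $k\in\mathbb N$ and $\epsilon_1,\epsilon_2>0$ with the following property. Let $\vartheta$ be a measure of mass at most $C$ on $[C^{-1},C]$, and let $|z|\ge1$. Suppose that $\vartheta$ gives mass at most $Cr^{\kappa'}$ to every interval of length $r\in[|z|^{-1},|z|^{-\epsilon_1}]$. Then
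\[
\Big|\int e^{izt_1\cdots t_k}\,d\vartheta(t_1)\cdots d\vartheta(t_k)\Big|\le C'|z|^{-\epsilon_2},
\]
where $C'$ depends only on $C$ and $\kappa'$.
\end{theorem}

Take $k,\epsilon_1,\epsilon_2$ for $\kappa'=\kappa/2$. Fix a multiple $m$ of $10$ with $\gamma=1/m\le\kappa/100$. The number $\sigma$ is chosen last. We write $U\lessapprox V$ if $U\le h^{-C\sigma}V$ for small $h$, with $C$ depending only on $\kappa$. The constants in $O(\sigma)$ also depend only on $\kappa$. Suppose, for a contradiction, that the integral in Proposition \ref{bilinear} exceeds $h^\sigma$ in modulus.

\subsection{Regularization}

For $s\in\{0,\gamma,2\gamma,\dots,1\}$, the intervals of \emph{level} $s$ are the dyadic subintervals of $I$ or $I'$ of one generation, with length $\asymp h^s$. Discard those of mass less than $h^3$, at a cost $O(h^2)$.

Sort the remaining points of $I$ by the masses, up to a factor $2$, of the $m+1$ intervals containing them. There are $O(|\log h|^{m+1})$ classes. Do the same in $I'$. Restrict $\mu$ and $\nu$ to one class each, so that the integral remains $\gtrapprox1$ in modulus.

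Call an interval \emph{occupied} if it meets the chosen class. There are numbers $S(s)$ such that each occupied interval of level $s$ in $I$ had original mass between $\frac12h^{S(s)}$ and $h^{S(s)}$. There are at most $2h^{-S(s)}$ such intervals. There are also $\gtrapprox h^{-S(s)}$ of them, since the restricted measure has mass $\gtrapprox1$. Hence $S(0)=O(\sigma)$, and the increments satisfy
\[
-O(\sigma)\le\Delta_i:=S((i+1)\gamma)-S(i\gamma)\le\gamma+O(\sigma).
\]
By \eqref{frost}, $S(\frac1{10})\ge\frac\kappa{10}-O(\sigma)$ and $S(1)\ge\frac12-O(\sigma)$. The same holds for the corresponding numbers $S'(s)$ of $\nu$.

\subsection{Duality of the scales}

We claim that
\begin{equation}\label{dual}
S'(1-s)=S(s)+\tfrac12-s+O(\sigma).
\end{equation}
Let $P\subset I$ have level $s$ and centre $y_P$, and put
\[
F(x)=\int_Pe^{i(d(x,y)-d(x,y_P))/h}f(y)\,d\mu(y).
\]
Since $d_{xy}\ne0$, integration by parts in $x$ on a slightly larger interval gives
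\[
\int_{I'}\big(|F|^2+|h^{1-s}F'|^2\big)dx\lesssim\iint_{P\times P}\frac{d\mu(y)\,d\mu(y')}{(1+|y-y'|/h)^2}\lesssim h^{S(s)+S(1)}.
\]
Sobolev's inequality on the intervals of level $1-s$ now yields
\[
\int|F|^2d\nu\lesssim h^{S'(1-s)+s-1+S(s)+S(1)}.
\]
Sum $\int|F|\,d\nu$ over the occupied intervals $P$. The sum is $\gtrapprox1$, and so
\[
S'(1-s)\le S(s)+1-s-S(1)+O(\sigma)\le S(s)+\tfrac12-s+O(\sigma).
\]
Exchanging $\mu$ with $\nu$ and $s$ with $1-s$ gives the opposite inequality. This proves \eqref{dual}. Taking $s=1$, we get $S(1)=\frac12+O(\sigma)$.

\subsection{Choice of two scales}

Put $c=\kappa\gamma/4$. We claim that there are $i\ge5$ and $q\in\{3,4\}$, with $i+q\le m-5$, such that
\begin{equation}\label{scales}
\Delta_i\ge c,\qquad \Delta_{i+q-1}\le\gamma-c .
\end{equation}
Indeed, $S(\frac1{10})-S(5\gamma)\ge\frac\kappa{20}-O(\sigma)$, so $\Delta_{i_0}\ge c$ for some $i_0$ with $5\le i_0<m/10$. If the claim fails, induction in steps of $2$ and $3$ gives $\Delta_l>\gamma-c\ge\frac34\gamma$ for all $l$ with $i_0+2\le l\le m-6$. As $m\ge100$, this forces $S(1)\ge0.6-O(\sigma)$, which is false.

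Put $s_1=i\gamma$ and $s_2=(i+q)\gamma$. Then
\begin{equation}\label{s12}
s_1\ge5\gamma,\qquad 1-s_2\ge5\gamma,\qquad 3\gamma\le s_2-s_1\le4\gamma .
\end{equation}

\subsection{Linearization}

Let $P\subset I$ run over the occupied intervals of level $s_1$, and $Q\subset I'$ over those of level $1-s_2$. Their centres are $y_P$ and $x_Q$. Let $\mu_P$ be $h^{-S(s_1)}\mu|_P$ translated by $-y_P$, and let $\nu_Q$ be $h^{-S'(1-s_2)}\nu|_Q$ translated by $-x_Q$. These measures have mass at most $1$. Write
\[
\E_P=h^{S(s_1)}\sum_P,\qquad \E_Q=h^{S'(1-s_2)}\sum_Q .
\]
The weight of each interval is at most twice its original mass.

Put $D_{QP}=d_{xy}(x_Q,y_P)$. By \eqref{s12}, on $Q\times P$ the phase $d(x_Q+v,y_P+w)/h$ equals $D_{QP}vw/h+O(h^\gamma)$, up to a function of $v$ and a function of $w$. Let $\tilde\nu_Q$ be the image of $\nu_Q\times\nu_Q$ under $(v,v')\mapsto(v-v')/h$. Two applications of Cauchy--Schwarz give, for $|f_1|,|g_1|\le1$,
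\[
\Big|\iint e^{iD_{QP}vw/h}f_1(w)g_1(v)\,d\mu_P\,d\nu_Q\Big|^4\le\int|\hat\mu_P(D_{QP}\xi)|^2d\tilde\nu_Q(\xi).
\]

The measure $\tilde\nu_Q$ is supported in $|\xi|\lesssim h^{-s_2}$. Let $\mu_P^*$ be the convolution of $\mu_P$ with a smooth probability density at scale $h^{s_2}$, so narrow that
\[
\Phi_P:=|\widehat{\mu_P^*}|^2\ge\tfrac12|\hat\mu_P|^2
\]
at all the frequencies $D_{QP}\xi$ which occur. By H\"older's inequality, $\E_Q\E_P\int\Phi_P(D_{QP}\xi)\,d\tilde\nu_Q\gtrapprox1$. Cauchy--Schwarz in $(Q,\xi)$ then gives
\[
\E_P\E_{P'}\E_Q\int\Phi_P(D_{QP}\xi)\,\Phi_{P'}(D_{QP'}\xi)\,d\tilde\nu_Q(\xi)\gtrapprox1 .
\]
By \eqref{frost}, the pairs with $|y_P-y_{P'}|\le h^{C_2\sigma}$ have total weight $O(h^{C_2\kappa\sigma})$. This is negligible if $C_2=C_2(\kappa)$ is large. So we can fix $P,P'$ with $|y_P-y_{P'}|>h^{C_2\sigma}$ and
\begin{equation}\label{pair}
\E_Q\int\Phi_P(D_{QP}\xi)\,\Phi_{P'}(D_{QP'}\xi)\,d\tilde\nu_Q(\xi)\gtrapprox1 .
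\end{equation}

\subsection{Approximate invariance under dilations}

Put $Z=h^{S(s_2)-S(s_1)-s_2}$. The density of $\mu_P^*$ is $O(Z)$. So by Plancherel's theorem
\begin{equation}\label{planch}
0\le\Phi_P\le1,\qquad\int\Phi_P\,d\xi\lesssim Z,
\end{equation}
and likewise for $P'$.

The integrand in \eqref{pair} is nonnegative, and its Fourier transform is supported in an interval of length $O(h^{s_1})$. It is therefore bounded by a constant times its convolution with $h^{s_1}(1+h^{s_1}|\xi|)^{-2}$. By \eqref{dual}, the mass which $\tilde\nu_Q$ gives to an interval of length $h^{-s_1}$ is
\[
\lesssim h^{S'(1-s_1)-S'(1-s_2)}\lessapprox h^{-s_1}Z^{-1}.
\]
Hence \eqref{pair} implies $\E_Q\int\Phi_P(D_{QP}\xi)\Phi_{P'}(D_{QP'}\xi)\,d\xi\gtrapprox Z$.

Let $\Phi=\Phi_{P'}$ and $t_Q=D_{QP'}/D_{QP}\asymp1$. Define an operator on $L^2(\mathbb R)$ by
\[
\mathcal MF(\xi)=\E_QF(t_Q\xi).
\]
We have shown that $\langle\Phi_P,\mathcal M\Phi\rangle\gtrapprox Z$. By \eqref{planch}, $\|\Phi_P\|_2^2$ and $\|\Phi\|_2^2$ are $O(Z)$, so $\|\mathcal M\Phi\|_2^2\gtrapprox Z$. The operator $\mathcal M$ is normal, because dilations commute. Jensen's inequality for the spectral measure of $\mathcal M^*\mathcal M$ gives
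\begin{equation}\label{lower}
\|\mathcal M^k\Phi\|_2^2\ge\|\mathcal M\Phi\|_2^{2k}\,\|\Phi\|_2^{2-2k}\gtrapprox Z .
\end{equation}

\subsection{Application of the sum-product theorem}

We now bound the left side of \eqref{lower} from above. By \eqref{planch}, $0\le\mathcal M^k\Phi\lesssim1$ and $\int\mathcal M^k\Phi\lesssim Z$. There are three ranges of $\xi$.

For $|\xi|\ge h^{-s_2-\gamma}$, the smoothing in $\mu^*_{P'}$ makes the contribution $O(h^\infty)$.

For $|\xi|\le h^{\gamma-s_2}$, apply Plancherel's theorem to $\mu_{P'}$ smoothed at scale $h^{s_2-\gamma}$. With \eqref{scales} this gives
\[
\int_{|\xi|\le h^{\gamma-s_2}}\mathcal M^k\Phi\,d\xi\lesssim h^{S(s_2-\gamma)-S(s_1)-s_2+\gamma}=Zh^{\gamma-\Delta_{i+q-1}}\le Zh^c .
\]

In the remaining range, let $\vartheta=\E_Q\delta_{t_Q}$, and let $p$ be the image of $\mu^*_{P'}\times\mu^*_{P'}$ under $(w,w')\mapsto w-w'$. Then
\[
\mathcal M^k\Phi(\xi)=\int\Big(\int e^{i\xi wt_1\cdots t_k}\,d\vartheta(t_1)\cdots d\vartheta(t_k)\Big)dp(w).
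\]
By \eqref{scales}, the set $|w|\le h^{s_1+\gamma}$ has $p$-mass $O(h^{\Delta_i})=O(h^c)$. For the other $w$ in the support of $p$, \eqref{s12} shows that $z=\xi w$ satisfies $h^{-\gamma}\le|z|\lesssim h^{-5\gamma}$.

We check the hypothesis of Theorem \ref{bourgain}. We have $t_Q=t(x_Q)$, where $t(x)=d_{xy}(x,y_{P'})/d_{xy}(x,y_P)$. By the second condition in \eqref{curved}, $t$ is monotone and
\[
|(\log t)'(x)|=\Big|\int_{y_P}^{y_{P'}}\partial_x\partial_y\log|d_{xy}|\,dy\Big|\gtrsim h^{C_2\sigma}.
\]
The intervals $Q$ have length $O(h^{5\gamma})$. Let $r\in[|z|^{-1},|z|^{-\epsilon_1}]$, so that $h^{5\gamma}\lesssim r\le h^{\gamma\epsilon_1}$. By \eqref{frost}, an interval of length $r$ has $\vartheta$-mass
\[
\lesssim(rh^{-C_2\sigma})^\kappa\le r^{\kappa/2},
\]
provided $2C_2\sigma\le\gamma\epsilon_1$. Theorem \ref{bourgain} now gives $\mathcal M^k\Phi(\xi)\lesssim h^c+h^{\gamma\epsilon_2}$ in this range.

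Altogether $\|\mathcal M^k\Phi\|_2^2\lesssim Z(h^c+h^{\gamma\epsilon_2})$. This contradicts \eqref{lower} if $\sigma$ is small in terms of $\kappa$. \qed

\section{Kuznecov bound on dyadic arcs: Proof of Proposition \ref{kuz}}

Let $w$ be a linear combination of the $\phi_j$ with $\lambda\le\lambda_j<2\lambda$. In the Neumann case the trace inequality gives
\[
\|w\|_{L^2(\partial M)}^2\lesssim\|w\|_2\|w\|_{H^1}\lesssim\lambda\|w\|_2^2 .
\]
In the Dirichlet case Rellich's identity gives
\[
\|\partial_\nu w\|_{L^2(\partial M)}^2\lesssim\|\nabla w\|_2^2+\|\nabla w\|_2\|\Delta w\|_2\lesssim\lambda^3\|w\|_2^2 .
\]
By duality, in both cases,
\begin{equation}\label{kuzbound}
\sum_{\lambda\le\lambda_j<2\lambda}|\langle u_j,f\rangle|^2\lesssim\lambda\|f\|_2^2\qquad(f\in L^2(\partial M)).
\end{equation}
This is a uniform version of the upper bound in the Kuznecov formula of \cite{HHHZ,JZ}. In particular $\|u_j\|_2^2\lesssim\lambda$.

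Bisect each boundary component repeatedly, down to arcs of length $\asymp\lambda^{-2}$. Let $V_j=\sum_P|\int_Pu_j|^2$, where $P$ runs over the arcs of all $O(\log\lambda)$ generations. By \eqref{kuzbound}, $\sum_jV_j\lesssim\lambda\log\lambda$. By Weyl's law and Chebyshev's inequality, $V_j\le\lambda^{-1}(\log\lambda)^{3/2}$ for all but a proportion $O((\log\lambda)^{-1/2})$ of these $j$.

Write $n=n(u_j)$. The boundary splits into $O(n+1)$ arcs on each of which $u_j\ge0$ or $u_j\le0$. Each is a disjoint union of $O(\log\lambda)$ dyadic arcs and a remainder of length $O(\lambda^{-2})$. By Cauchy--Schwarz,
\[
\|u_j\|_1^2\lesssim(n+1)\big(V_j\log\lambda+\lambda^{-2}\|u_j\|_2^2\big)\lesssim(n+1)\lambda^{-1}(\log\lambda)^{5/2}
\]
for the non-exceptional $j$. This proves the proposition. \qed

\section{Proof of Theorem \ref{general}}

\subsection{Proof of Theorem \ref{L1}}

Take $\kappa$ from Proposition \ref{cluster}, and let $\sigma=\sigma(\kappa/30)$ be given by Proposition \ref{bilinear}. Let $\mathcal L$ be the finite list $\frac1{20},\frac1{40},\frac1{80},\dots$, stopped at the first term $\epsilon_*\le\sigma$. Fix
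\[
0<\delta<\min(\sigma/3,\ \kappa\epsilon_*/2).
\]
Let $A$ be the intersection of the sets $A_\epsilon$, $\epsilon\in\mathcal L$, with the set of Theorem \ref{QE}. It has density one. We show that $A\cap\mathcal E_\delta$ is finite. Suppose not, and let $j\to\infty$ in this set.

Choose $a\ge0$, $a\not\equiv0$, as in Lemma \ref{transfer}, for a patch on which \eqref{curved} holds. This is possible by Lemma \ref{patch}. By Theorem \ref{QE} and Lemma \ref{transfer},
\[
\B(u,u)\to\omega(a)>0 .
\]

For each $\epsilon\in\mathcal L$, divide $\partial M$ into arcs of length between $\frac12h^\epsilon$ and $h^\epsilon$. Call such an arc \emph{heavy} if the integral of $|u|$ over it exceeds $h^{\kappa\epsilon}h^{1/4-\delta}$. There are at most $h^{-\kappa\epsilon}$ heavy arcs for each $\epsilon$. By Proposition \ref{cluster}, the $L^2$ norm of $u$ on the union of all heavy arcs is $o(1)$. Also, since $\|u\|_2\lesssim1$, the $L^1$ norm of $u$ on $\{|u|>h^{-1/4-3\delta}\}$ is $O(h^{1/4+3\delta})$.

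Let $v$ be obtained from $u$ by setting it to zero on these two sets. Applying the first bound in \eqref{Bbounds} to the first set, and the second bound to the second, we get
\begin{equation}\label{Bv}
\B(v,v)=\B(u,u)+o(1)+O(h^{2\delta})\to\omega(a)>0 .
\end{equation}

Let $\mu$ and $\nu$ be the restrictions of $h^{-1/4+\delta}|v|\,ds$ to $I$ and $I'$. They have mass at most $1$. An interval of length $h$ has mass at most $h^{1/2-2\delta}\le h^{1/2-\sigma}$. Given $r\in[h,h^\sigma]$, take the largest $\epsilon\in\mathcal L$ with $r\le h^\epsilon$. Then $h^\epsilon\le r^{1/20}$. So an interval of length $r$ has mass at most $Ch^{\kappa\epsilon}\le r^{\kappa/30}$ for small $h$.

Thus Proposition \ref{bilinear} applies. Expanding $b(x,y)$ in an absolutely convergent Fourier series, we find
\[
|\B(v,v)|\lesssim h^{-1/2}\,h^{1/2-2\delta}\,h^\sigma\to0 .
\]
This contradicts \eqref{Bv}. \qed

\subsection{Topological argument and conclusion}

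The next lemma is the Euler inequality of \cite[\S6.3]{JZ}. We include a proof which is not affected by corners.

\begin{lemma}\label{euler}
$N(\phi_j)\ge\frac12n(u_j)+\chi(M)$.
\end{lemma}

\begin{proof}
Mark $n>0$ boundary points, none of them a corner, at which $u_j$ is nonzero and alternates in sign around each marked component. Each marked point is adjacent to a single nodal domain. Consecutive points are adjacent to different domains. In each of the $q$ domains which occur, join one interior point to all its marked points by arcs which are otherwise disjoint.

These stars and the marked boundary components form a graph with $n+q$ vertices and $2n$ edges. A face which is a disc is bordered by at least two of the $n$ boundary edges, since the ends of such an edge belong to different stars. So at most $n/2$ faces are discs. All other faces have Euler characteristic at most $0$. Hence
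\[
\chi(M)\le(n+q)-2n+n/2,
\]
that is, $q\ge n/2+\chi(M)$. The inequality for $n(u_j)=0$ is trivial.
\end{proof}

By Theorem \ref{L1} and Proposition \ref{kuz},
\[
n(u_j)+1\ge\lambda_j^{\frac12+2\delta}(\log\lambda_j)^{-3}
\]
for a set of $j$ of density one. With Lemma \ref{euler}, and after discarding finitely many $j$, this proves Theorem \ref{general}, and hence Theorem \ref{main}. \qed

\appendix
\section{Sets of density one}

A set $A\subset\mathbb N$ has density one if $\#(A\cap[1,N])/N\to1$. By Weyl's law it suffices that $A$ omit $o(\lambda^2)$ of the indices with $\lambda\le\lambda_j<2\lambda$, as $\lambda\to\infty$ through powers of $2$.

\begin{lemma}\label{density}
For $n=1,2,\dots$ let $Y^{(n)}_j\ge0$ satisfy $\lambda^{-2}\sum_{\lambda\le\lambda_j<2\lambda}Y_j^{(n)}\to0$ as $\lambda\to\infty$ through powers of $2$. Then there is a set of density one along which $Y_j^{(n)}\to0$ for every $n$.
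\end{lemma}

\begin{proof}
Let $L=L(\lambda)$ tend to infinity so slowly that
\[
\sum_{n\le L}\ \sum_{\lambda\le\lambda_j<2\lambda}Y_j^{(n)}\le\lambda^2L^{-2}.
\]
In each window delete those $j$ for which $Y_j^{(n)}>1/L$ for some $n\le L$. At most $\lambda^2/L$ indices are deleted.
\end{proof}

\end{document}
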